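\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,framed}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newenvironment{restate}[2]{\par\medskip\noindent\textbf{#1~\ref{#2}.}\itshape}{\par\medskip}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\diam}{diam}
\newcommand{\ncl}[1]{\langle\!\langle #1 \rangle\!\rangle}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\ZZ}{\mathbb{Z}}

\title{The normal generator problem for mapping classes is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $S$ be a surface of genus at least $29$ with at most one marked point. We show that no algorithm decides whether a single mapping class normally generates $\Mod(S)$. This remains so when the class is known to be pseudo-Anosov and its normal closure is known to be either free or the whole group.

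Consequently one cannot decide whether two mapping classes have the same normal closure. We also find a one-relator quotient of $\Mod(S)$ with unsolvable word problem, and show that normal generators cannot be recognised in braid groups with at least $59$ strands. Finally, on every closed surface of sufficiently large genus it is undecidable whether the normal closure of a mapping class is purely pseudo-Anosov.
\end{abstract}

\noindent\textbf{Keywords.} mapping class group; pseudo-Anosov; normal closure; undecidability.

\section{Introduction}

Let $S$ be a closed, connected, oriented surface with a finite, possibly empty, set of marked points. Elements of its mapping class group $\Mod(S)$ will be given to algorithms as words in a fixed finite generating set. We write $\ncl{h}$ for the normal closure of $h$, and call $h$ a \emph{normal generator} if $\ncl{h} = \Mod(S)$.

The basic questions about the conjugacy class of $h$ have low complexity. Bell showed that recognising pseudo-Anosov classes and testing conjugacy both lie in $\mathbf{NP} \cap \textbf{co-NP}$ \cite{Bell}. The first of these can now be done in polynomial time \cite{BellWebb, MSTY}, even when the surface varies \cite{Baroni}. Here we ask the corresponding questions about the subgroup that the conjugacy class generates.

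\begin{problem}[The Normal Generator Problem]
Given $h \in \Mod(S)$, decide whether $\ncl{h} = \Mod(S)$.
\end{problem}

Long asked whether a pseudo-Anosov class can be a normal generator \cite{Long}. Lanier and Margalit showed that many are \cite{LM}. On a closed surface of genus at least three, they settled the problem for periodic classes and proved that every pseudo-Anosov class of stretch factor less than $\sqrt{2}$ normally generates. In the other direction, Dahmani, Guirardel and Osin showed that a suitable power of any pseudo-Anosov class has free normal closure \cite{DGO}. Clay, Mangahas and Margalit did the same for many reducible classes \cite{CMM}, and Maher and Tiozzo showed that random mapping classes have free normal closure \cite{MT}.

In Section~\ref{sec:generators} we prove that no computable criterion separates these two kinds of behaviour.

\begin{restate}{Corollary}{cor:main}
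Suppose that $S$ has genus at least $29$ and at most one marked point. Then the normal generator problem is undecidable, even for pseudo-Anosov classes whose normal closure is either free or $\Mod(S)$.
\end{restate}

The same construction gives a pseudo-Anosov class $h$ for which $\Mod(S) / \ncl{h}$ has unsolvable word problem (Corollary~\ref{cor:word}). It gives one that normally generates every finite quotient but has free normal closure (Corollary~\ref{cor:finite}). It also applies to braid groups with at least $59$ strands (Theorem~\ref{thm:braids}).

The two problems of \cite{Bell} have direct analogues for normal closures.

\begin{problem}[The Normal Conjugacy Problem]
Given $h, h' \in \Mod(S)$, decide whether $\ncl{h} = \ncl{h'}$.
\end{problem}

\begin{problem}[The Normal Pseudo-Anosov Problem]
Given $h \in \Mod(S)$, decide whether $\ncl{h}$ is \emph{purely pseudo-Anosov}, meaning that all of its non-trivial elements are pseudo-Anosov.
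\end{problem}

The first is undecidable on the surfaces of Corollary~\ref{cor:main}, as we may take $h'$ to be a fixed normal generator. For the second, Ivanov asked whether non-trivial purely pseudo-Anosov normal subgroups exist at all \cite{Ivanov}, and they were constructed in \cite{DGO}. In Section~\ref{sec:pA} we show that they cannot be recognised.

\begin{restate}{Corollary}{cor:pA}
The normal pseudo-Anosov problem is undecidable on every closed, unmarked surface of sufficiently large genus.
\end{restate}

For the normal closure of a finite \emph{set}, results of this kind are to be expected from the Adian--Rabin theorem \cite{Rabin} and small cancellation theory over $\Mod(S)$ \cite{DGO, Hull}. The difficulty is to make do with one element. In a free group, for instance, a single relator always gives a solvable word problem.

Our way around this uses the large abelian subgroups of $\Mod(S)$. Suppose that $\gamma_1, \ldots, \gamma_k$ are disjoint curves and that $r_i$ fixes every $\gamma_j$ with $j \neq i$. The single relation $r_1 \cdots r_k = 1$ expresses $r_i$ in terms of classes that fix $\gamma_i$. So it forces $r_i$ to commute with the Dehn twist about $\gamma_i$, for every $i$. We show that $29$ such commutation relations suffice to run an Adian--Rabin construction. Section~\ref{sec:presentations} supplies the words. Section~\ref{sec:deep} shows that they cause no unintended collapse, using the free product theorem of \cite{CMM} and the Dehn filling theorem of \cite{DGO}.

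\subsection{Conventions}

Curves are essential, simple and closed, and are taken up to isotopy. For a multicurve $A$ we write $T_A$ for the product of the left Dehn twists about its components. Our commutator is $[x,y] = xyx^{-1}y^{-1}$. The curve graph $\calC(Y)$ of a subsurface $Y$ is hyperbolic, and pseudo-Anosov classes of $Y$ act on it loxodromically \cite{MM1}. We detect normal generators by a standard criterion; compare \cite{LM}.

\begin{lemma}
\label{lem:collapse}
Suppose that $S$ has genus at least three and at most one marked point, and that the curves $\alpha$ and $\epsilon$ meet exactly once. Any quotient of $\Mod(S)$ in which $T_\alpha$ and $T_\epsilon$ commute is trivial.
\end{lemma}

\begin{proof}
The braid relation gives $T_\alpha = T_\epsilon$ in the quotient. After conjugating, the same holds for any two curves that meet once. Hence the Humphries generators all have the same image and the quotient is cyclic. But $\Mod(S)$ is perfect \cite[Chapters~4 and~5]{FM}.
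\end{proof}

\section{Presentations}
\label{sec:presentations}

Borisov found a group with twelve relators and unsolvable word problem \cite{Borisov}. We fix such a group
\[ U = \langle x_1, \ldots, x_q \mid s_1, \ldots, s_{12} \rangle, \]
in which no $s_j$ is freely trivial. Let $F$ be the free group on $u$ and $v$. We need a form of the Adian--Rabin construction in which the non-trivial outputs have no short relations. The proof follows the usual small cancellation embedding method \cite[Section~V.10]{LS}.

\begin{proposition}
\label{prop:rabin}
For each $\ell$ there is an algorithm which takes a word $w$ in the generators of $U$ and returns non-trivial elements $R_1, \ldots, R_{14} \in F$, with $R_{14} \in v[F,F]$, whose normal closure $N_w \lhd F$ has the following properties.
\begin{enumerate}
\item If $w = 1$ in $U$ then $N_w = F$.
\item If $w \neq 1$ in $U$ then every non-trivial element of $N_w$ has length greater than $\ell$.
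\item If $w \neq 1$ in $U$ then from any word $y$ in the generators of $U$ we can compute $\bar{y} \in F$ such that $\bar{y} \in N_w$ when $y = 1$ in $U$, and $[\bar{y}, u] \notin N_w$ otherwise.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $m = \max(\ell, 20)$. For $1 \leq j \leq q+2$ define
\[ D_j(z) = \prod_{i=1}^{m} [u^{2(jm+i)}, z]. \]
Let $P_w$ be the quotient of $U * \langle u \rangle * \langle v \rangle$ by the relators
\begin{equation}
\label{eq:relators}
x_j^{-1} D_j(v) \quad (1 \leq j \leq q), \qquad u D_{q+1}(w), \qquad v D_{q+2}(w).
\end{equation}
Write $\bar{y}$ for the result of substituting $D_j(v)$ for each $x_j$ in $y$. Eliminating the $x_j$ shows that $P_w = F / N_w$, where
\[ R_j = \bar{s}_j \quad (j \leq 12), \qquad R_{13} = u D_{q+1}(\bar{w}), \qquad R_{14} = v D_{q+2}(\bar{w}). \]
In a reduced product of the $D_j(v)^{\pm 1}$, cancellation affects at most two syllables at each end of a factor. So the $D_j(v)$ generate freely and $R_1, \ldots, R_{12}$ are non-trivial. The last two relators lie in $u[F,F]$ and $v[F,F]$.

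If $w = 1$ in $U$ then the last two relators of \eqref{eq:relators} are $u$ and $v$. This proves (1).

Suppose that $w \neq 1$. Each relator in \eqref{eq:relators} is then cyclically reduced in the free product and has at least $4m$ syllables. The exponents of $u$ in it form a cyclic sequence $e_1, -e_1, \ldots, e_m, -e_m$, except that in one relator the first term is increased by one. The $e_i$ are distinct even numbers, and different relators use different ones. Thus a negative exponent and the positive exponent that follows it determine the relator, the direction in which it is read and the position in it.

A piece therefore cannot contain three complete $u$--syllables, and so it has at most $11$ syllables. As $11 < 4m/6$, the symmetrised set of relators satisfies $C'(1/6)$. By \cite[Theorem~V.9.3]{LS}, every non-trivial element of the free product that dies in $P_w$ has more than $2m$ syllables. This proves (2). It also proves (3), since $[y,u]$ has four syllables when $y \neq 1$ in $U$.
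\end{proof}

\section{Free normal subgroups}
\label{sec:deep}

We now place $F$ inside $\Mod(S)$. For this section we fix:
\begin{itemize}
\item a multicurve $\mu$, possibly empty, and a component $Y$ of $S - \mu$ of complexity at least two, such that any other components are twice-marked discs, and
\item multicurves $A$ and $B$ in $Y$ that together fill $Y$.
\end{itemize}
Every curve that is not in $\mu$ then meets $Y$ essentially. Let $t = T_A$ and $t' = T_B$. For use with braid groups we allow one variant: if $A$ and $B$ are single curves bounding twice-marked discs, then $t$ and $t'$ may be the corresponding half twists. Put
\[ \Gamma = \langle t, t' \rangle \qquad \text{and} \qquad Z = \Stab(\mu) \cap \Stab(A) \cap \Stab(B). \]
Note that $Z$ centralises $\Gamma$.

\begin{theorem}
\label{thm:deep}
There are words $u$ and $v$ in $t$ and $t'$ such that $v = t$ holds in every group generated by $t$ and $t'$ in which $u$ is central. In $\Gamma$ they freely generate a subgroup $K$ with the following property.

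For every $C$ there is an $\ell$ such that, whenever $N \lhd K$ has no non-trivial element of length at most $\ell$ in $u$ and $v$:
\begin{enumerate}
\item every non-trivial element of $N$ has translation length at least $C$ on $\calC(Y)$,
\item the normal closure $M$ of $N$ in $\Mod(S)$ is free and $M \cap K = N$, and
\item if $\mu$ is empty then $M$ is purely pseudo-Anosov.
\end{enumerate}
\end{theorem}

So making $K$ central in $\Gamma$ also makes the twist $t$ central, whereas long relations in $K$ have no further consequences in $K$.

\subsection{A separated subgroup}

Regard the boundary components of $Y$ as marked points. Thurston's construction gives a singular flat structure on $Y$ whose horizontal and vertical cylinders have cores $A$ and $B$ \cite{Thurston} \cite[Section~14.1]{FM}. The twists $T_A$ and $T_B$ are affine, with parabolic derivatives. So are the half twists of the variant. Indeed, in that case one boundary circle of the cylinder runs along both sides of a segment joining the two marked points, so we may shear by half of the circumference.

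The class $b = T_A T_B^{-1}$ is pseudo-Anosov on $Y$, and its invariant foliations are straight line foliations of the flat structure. Choose a component $o$ of $A$ and a $b$--invariant quasi-geodesic line $L \subseteq \calC(Y)$ through $o$. An \emph{axis} is a translate of $L$ by an element of $\Stab(\mu)$. We use two standard facts.
\begin{itemize}
\item There is a $\tau > 0$ such that $d(o, b^k o) = |k| \tau + O(1)$.
\item For each $r$ there is a bound on the distance for which two axes can $r$--fellow travel, unless they have the same endpoints \cite[Propositions~6 and~11]{BF}.
\end{itemize}

\begin{lemma}
\label{lem:axes}
Let $k \neq 0$ and $\psi \in \Gamma$. The axes $\psi L$ and $\psi t^k L$ have no common endpoint. Any $z \in \Stab(\mu)$ that fixes all four of their endpoints lies in $Z$.
\end{lemma}

\begin{proof}
The endpoints of $L$ correspond to the two eigendirections of $b$. A parabolic matrix preserves no pair of directions. Two pseudo-Anosov classes that share one invariant foliation share both. This gives the first claim.

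The class $z$ preserves four straight line foliations projectively. A transverse pair of measured foliations determines its flat structure, so $z$ is affine on $Y$. Its derivative has four eigendirections and so is $\pm I$. Hence $z$ preserves the horizontal and the vertical cylinder decompositions.
\end{proof}

Let $a = b^m$, where $m$ is large, and define
\[ u = t^3 \, a \, t \, a^2 \, t \, a^3 \, t^{-4} \qquad \text{and} \qquad v = t^2 \, a^4 \, u \, a^5 \, u^{-1} \, a^{-9} \, t^{-1}. \]
If $u$ is central then $v = t$, as required. Let $K = \langle u, v \rangle$. Let $Q \subseteq \calC(Y)$ be the set of components of the multicurves $k(A)$, for $k \in K$. This set is invariant under $KZ$.

\begin{proposition}
\label{prop:separated}
If $m$ is sufficiently large then $u$ and $v$ freely generate $K$, and the orbit map $K \to \calC(Y)$ is a quasi-isometric embedding. Moreover there is a $D$ such that, for all $\phi \in \Stab(\mu) - KZ$, the nearest point projection of $\phi(Q)$ to $Q$ has diameter at most $D$.
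\end{proposition}

\begin{proof}
In this proof $O(1)$ denotes a bound that is independent of $m$.

The words $u$, $u^{-1}$, $v$ and $v^{-1}$ begin with four different powers of $t$, namely $t^3$, $t^4$, $t^2$ and $t$. Hence a reduced word in these four \emph{letters} expands as
\[ t^{i_0} a^{k_1} t^{i_1} a^{k_2} \cdots a^{k_s} t^{i_s}, \qquad 1 \leq |i_j| \leq 4, \quad 1 \leq |k_j| \leq 9. \]
As $t$ fixes $o$, such a word traces out a path made of \emph{segments}. The $j$th segment is a translate of the part of $L$ from $o$ to $a^{k_j} o$, and we call $|k_j|$ its \emph{size}. Its ends are $|k_j| m \tau + O(1)$ apart.

By Lemma~\ref{lem:axes}, consecutive segments lie on axes with no common endpoint. Only finitely many relative positions occur, so the Gromov products at the corners are $O(1)$. For large $m$, the local-to-global principle shows that all of these paths are quasi-geodesics, with constants independent of $m$. This proves the first claim and shows that $Q$ is quasi-convex.

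Now suppose that the projection of $\phi(Q)$ to $Q$ has diameter greater than $D$, where $D$ is large depending on $m$. By hyperbolicity there are two paths as above, a $K$--translate $P$ and a $\phi K$--translate $P'$, that $O(1)$--fellow travel for as many letters as we wish. We work well inside this stretch. Call two segments \emph{parallel} if their axes have the same endpoints. Segments that are not parallel fellow travel for a distance of only $O(1)$.

Let $\sigma$ be a segment of $P$. Any segment of $P'$ that runs entirely alongside $\sigma$ is parallel to it, and two consecutive segments of $P'$ cannot both be parallel to it. So $\sigma$ runs alongside at most three segments of $P'$, and all but $O(1)$ of it runs alongside a single parallel segment $\sigma'$. Exchanging the roles of the paths, we see that the ends of $\sigma$ and $\sigma'$ agree up to $O(1)$. For large $m$ they therefore have the same size. Thus the segments of $P$ and $P'$ correspond in order, with equal sizes.

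The sequences of sizes in $u$ and $v$ are
\[ (1,2,3) \qquad \text{and} \qquad (4,1,2,3,5,3,2,1,9), \]
and those in $u^{-1}$ and $v^{-1}$ are their reverses. If a letter $v^{\pm 1}$ of $P$ lies in our stretch, then the positions of $4$, $5$ and $9$ show that $P'$ has the same letter in the same place. Otherwise $P$ spells a long power of $u^{\pm 1}$. Then so does $P'$, as no size greater than three appears. The cyclic order of $1, 2, 3$ shows that the signs agree and that the letters line up.

In either case there are $k, k' \in K$ and a letter, with path $P_0$, such that $k P_0$ and $\phi k' P_0$ correspond segment by segment. Hence $z = k^{-1} \phi k'$ fixes both endpoints of the axis of each segment of $P_0$. By Lemma~\ref{lem:axes} we have $z \in Z$, and so $\phi \in KZ$.
\end{proof}

We fix such an $m$ from now on.

\subsection{Passing to the normal closure}

Suppose that a group $G$ acts on a set $\calQ$. Suppose also that for each $Q_0 \in \calQ$ we have a symmetric function $d_{Q_0} \geq 0$ on pairs of elements of $\calQ - \{Q_0\}$ that satisfies the triangle inequality, and that these functions are $G$--equivariant. The \emph{projection axioms} of Bestvina, Bromberg and Fujiwara \cite{BBF} ask for a constant $\kappa$ such that:
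\begin{itemize}
\item[(P1)] $\min(d_{Q_0}(Q_1, Q_2), d_{Q_1}(Q_0, Q_2)) \leq \kappa$ for all distinct $Q_0$, $Q_1$ and $Q_2$, and
\item[(P2)] for all $Q_1$ and $Q_2$, only finitely many $Q_0$ have $d_{Q_0}(Q_1, Q_2) > \kappa$.
\end{itemize}

\begin{theorem}[{\cite[Theorem~1.6]{CMM}}]
\label{thm:spinning}
If the projection axioms hold then there is a constant $\Lambda$ with the following property. Let $N_{Q_0} \leq \Stab(Q_0)$, for $Q_0 \in \calQ$, be an equivariant family of subgroups. Suppose that $d_{Q_0}(Q_1, k Q_1) \geq \Lambda$ whenever $Q_1 \neq Q_0$ and $1 \neq k \in N_{Q_0}$. Then the subgroup generated by the family is the free product of some of its members.
\end{theorem}

We take $\calQ$ to be the $\Mod(S)$--orbit of the set of curves $Q$. Each $Q_i \in \calQ$ fills a translate $Y_i$ of $Y$. Define the \emph{shadow} of $Q_1$ in $\calC(Y_0)$ to be $Q_1$ itself if $Y_1 = Y_0$, and the subsurface projection of $\partial Y_1$ otherwise. The latter is non-empty, because $\partial Y_1$ then contains a curve that is not in $\partial Y_0$. In particular, distinct translates of $Y$ always \emph{overlap}: the boundary of each meets the other essentially.

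For $Q_1 \neq Q_0$, let $\pi_{Q_0}(Q_1)$ be the nearest point projection of this shadow to $Q_0$. These sets have uniformly bounded diameter, by Proposition~\ref{prop:separated} and because subsurface projections of multicurves are bounded. Working in $\calC(Y_0)$, put
\[ d_{Q_0}(Q_1, Q_2) = \diam(\pi_{Q_0}(Q_1) \cup \pi_{Q_0}(Q_2)). \]

\begin{lemma}
\label{lem:axioms}
These functions satisfy the projection axioms.
\end{lemma}

\begin{proof}
We start with (P1). If $Y_0 = Y_1$ then $Q_0$ and $Q_1$ are quasi-convex subsets of one hyperbolic space, with bounded projections to each other. No point can project far from $\pi_{Q_0}(Q_1)$ on $Q_0$ and also far from $\pi_{Q_1}(Q_0)$ on $Q_1$. We apply this to a point in the shadow of $Q_2$.

Suppose instead that $Y_0 \neq Y_1$. If $Y_2 = Y_1$ then $Q_1$ and $Q_2$ have the same shadow in $\calC(Y_0)$, so the first term is bounded. The case $Y_2 = Y_0$ is symmetric. If all three subsurfaces are distinct then Behrstock's inequality \cite[Theorem~4.3]{Behrstock} bounds one of $d_{Y_0}(\partial Y_1, \partial Y_2)$ and $d_{Y_1}(\partial Y_0, \partial Y_2)$. Nearest point projection is coarsely Lipschitz, so (P1) follows.

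For (P2), suppose that $d_{Q_0}(Q_1, Q_2)$ is large. Then either $Y_0 \in \{Y_1, Y_2\}$ or $d_{Y_0}(\partial Y_1, \partial Y_2)$ is large. This leaves finitely many possibilities for $Y_0$ \cite[Lemma~6.2]{MM2}. For each of these, fix a geodesic in $\calC(Y_0)$ joining the shadows of $Q_1$ and $Q_2$. It has a long subsegment close to $Q_0$. By Proposition~\ref{prop:separated} this subsegment determines $Q_0$, and the geodesic has only finitely many subsegments.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deep}]
Since $N$ is normal in $K$, every $K$--conjugate of a non-trivial $k \in N$ has length greater than $\ell$. The orbit map is a quasi-isometric embedding. So for large $\ell$ the element $k$ has translation length at least $C$, which is (1), and it moves every point of $Q$ a distance of at least $\Lambda$.

By Proposition~\ref{prop:separated} the stabiliser of $Q$ in $\Mod(S)$ is $KZ$, which normalises $N$. Thus $N_{\phi(Q)} = \phi N \phi^{-1}$ is a well defined equivariant family, and it satisfies the hypothesis of Theorem~\ref{thm:spinning}. Hence $M$ is a free product of conjugates of the free group $N$, and so it is free.

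We may assume that $N \neq 1$. Some conjugate of $N$ is a free factor of $M$. As $M$ is normal, $N$ itself is a free factor, and so $N$ is its own normaliser in $M$. Therefore $M \cap K = N$. This proves (2).

For (3), let $\mu$ be empty. Then $Z$ is finite. Proposition~\ref{prop:separated} says that $KZ$ acts properly on $\calC(S)$, has quasi-convex orbits and is geometrically separated. By \cite[Theorem~4.42]{DGO} it is hyperbolically embedded in $\Mod(S)$. By \cite[Theorem~5.4]{Osin} we may choose the relative Cayley graph so that $\Mod(S)$ acts on it acylindrically.

The Dehn filling theorem \cite[Theorem~7.19]{DGO} gives a finite set of non-trivial elements of $KZ$ with the following property. If $N \lhd KZ$ avoids this set, then each element of $M$ is either conjugate into $N$ or loxodromic on the relative Cayley graph. Our $N$ avoids it when $\ell$ is large. Non-trivial elements of $N$ are loxodromic on $\calC(S)$, and so are pseudo-Anosov. A loxodromic element of an acylindrical action has infinite order and no non-trivial power in a subgroup $\ZZ^2$, so it too is pseudo-Anosov.
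\end{proof}

\section{Normal generators}
\label{sec:generators}

Until Section~\ref{sub:braids}, the surface $S$ has genus at least $29$ and at most one marked point.

Choose disjoint curves $\gamma_1, \ldots, \gamma_{29}$ whose union does not separate $S$. Let $\mu_i$ be the union of those other than $\gamma_i$, and let $Y_i = S - \mu_i$. The $Y_i$ pairwise overlap and together fill $S$. By a theorem of Clay, Leininger and Mangahas \cite[Theorem~6.1]{CLM}, there is a constant $C > 0$ such that $r_1 \cdots r_{29}$ is pseudo-Anosov whenever each $r_i$ is supported on $Y_i$ and has translation length at least $C$ on $\calC(Y_i)$.

Put $\mu = \mu_1$, $Y = Y_1$ and $\alpha = \gamma_1$. Let $\epsilon$ be a curve in $Y$ that meets $\alpha$ once. Let $\beta$ be the image of $\alpha$ under a high power of a pseudo-Anosov class of $Y$, so that $\alpha$ and $\beta$ fill $Y$. None of $\alpha$, $\beta$ and $\epsilon$ separates $Y$.

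Apply Theorem~\ref{thm:deep} with $A = \alpha$, $B = \beta$ and this value of $C$ to obtain $K \leq \Gamma = \langle T_\alpha, T_\beta \rangle$ and $\ell$. We identify $K$ with $F$.

\begin{framed}
\noindent
Given a word $w$ in the generators of $U$:
\begin{enumerate}
\item Compute $R_1, \ldots, R_{14} \in K$ using Proposition~\ref{prop:rabin}.
\item List the $29$ pairs
\[ (R_j, \alpha) \ \text{ and } \ (R_j^{-1}, \beta) \quad (1 \leq j \leq 14), \qquad (R_{14}, \epsilon) \]
as $(\rho_1, \delta_1), \ldots, (\rho_{29}, \delta_{29})$.
\item Put $r_i = c_i \rho_i c_i^{-1}$, where $c_i \in \Mod(S)$ takes $\mu$ to $\mu_i$ and $\delta_i$ to $\gamma_i$.
\item Return $f_w = r_1 r_2 \cdots r_{29}$.
\end{enumerate}
\end{framed}

The $c_i$ exist by the change of coordinates principle, since $\mu \cup \delta_i$ does not separate $S$. They do not depend on $w$, and so $f_w$ is computable from $w$.

\subsection{Trivial words give normal generators}

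\begin{lemma}
\label{lem:split}
In $\Mod(S) / \ncl{f_w}$, every element of $N_w$ commutes with $\Gamma$, and $R_{14}$ commutes with $T_\epsilon$.
\end{lemma}

\begin{proof}
If $j \neq i$ then $r_j$ fixes $\gamma_i$, and so commutes with $T_{\gamma_i}$. In the quotient we have
\[ r_i = (r_1 \cdots r_{i-1})^{-1} (r_{i+1} \cdots r_{29})^{-1}. \]
Hence $r_i$ commutes with $T_{\gamma_i}$ there too. Conjugating by $c_i^{-1}$ shows that $\rho_i$ commutes with $T_{\delta_i}$. In particular each $R_j$ is central in the image of $\Gamma$. The same then holds for any product of $K$--conjugates of the $R_j^{\pm 1}$.
\end{proof}

\begin{proposition}
\label{prop:yes}
If $w = 1$ in $U$ then $f_w$ is a normal generator.
\end{proposition}

\begin{proof}
We work in $\Mod(S) / \ncl{f_w}$. Since $N_w = K$, Lemma~\ref{lem:split} shows that $K$ is central in $\Gamma$. As $u$ is central, $v = T_\alpha$. As $K$ is abelian, $R_{14} = v$. Therefore $T_\alpha$ commutes with $T_\epsilon$, and the quotient is trivial by Lemma~\ref{lem:collapse}.
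\end{proof}

\subsection{Non-trivial words give free normal closures}

\begin{proposition}
\label{prop:no}
If $w \neq 1$ in $U$ then $f_w$ is pseudo-Anosov, $\ncl{f_w}$ is free and $\ncl{f_w} \cap K \subseteq N_w$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:rabin}(2), Theorem~\ref{thm:deep} applies to $N_w$. Each $r_i$ is conjugate to an element of $N_w$, so $\ncl{f_w}$ lies in the free group $M$. Also $M \cap K = N_w$. Finally, each $\rho_i$ is non-trivial, so $r_i$ has translation length at least $C$ on $\calC(Y_i)$. Hence $f_w$ is pseudo-Anosov.
\end{proof}

\begin{theorem}
\label{thm:main}
There is an algorithm which takes a word $w$ in the generators of $U$ and returns a pseudo-Anosov class $h_w$. If $w = 1$ in $U$ then $\ncl{h_w} = \Mod(S)$, and otherwise $\ncl{h_w}$ is free.
\end{theorem}

\begin{proof}
We can decide whether $f_w$ is pseudo-Anosov \cite{Bell, Baroni}. If it is, let $h_w = f_w$. If it is not, then $w = 1$ by Proposition~\ref{prop:no}, and we return a fixed pseudo-Anosov normal generator. Such a class occurs among the $f_w$, as otherwise testing whether $f_w$ is pseudo-Anosov would solve the word problem in $U$.
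\end{proof}

\subsection{Consequences}

Since $\Mod(S)$ is not free and $U$ has unsolvable word problem, Theorem~\ref{thm:main} gives:

\begin{corollary}
\label{cor:main}
Suppose that $S$ has genus at least $29$ and at most one marked point. Then the normal generator problem is undecidable, even for pseudo-Anosov classes whose normal closure is either free or $\Mod(S)$. \qed
\end{corollary}

For the same reason one cannot decide whether $\ncl{h}$ is free, has finite index, has torsion or contains the Torelli group.

\begin{corollary}
\label{cor:word}
On these surfaces there is a pseudo-Anosov class $h$ such that $\Mod(S) / \ncl{h}$ has unsolvable word problem.
\end{corollary}

\begin{proof}
Fix $w \neq 1$ and let $h = f_w$. Let $y$ and $\bar{y}$ be as in Proposition~\ref{prop:rabin}(3). If $y = 1$ in $U$ then $\bar{y} \in N_w$, and so $[\bar{y}, u] \in \ncl{h}$ by Lemma~\ref{lem:split}. Otherwise $[\bar{y}, u] \in K - N_w$, and so $[\bar{y}, u] \notin \ncl{h}$ by Proposition~\ref{prop:no}.
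\end{proof}

\begin{corollary}
\label{cor:finite}
On these surfaces there is a pseudo-Anosov class with free normal closure whose image normally generates every finite quotient of $\Mod(S)$.
\end{corollary}

\begin{proof}
Otherwise the finitely presented group $\Mod(S) / \ncl{h_w}$ would have a non-trivial finite quotient exactly when $w \neq 1$. Searching for such quotients would enumerate the non-trivial words of $U$, and so solve its word problem.
\end{proof}

\subsection{Braid groups}
\label{sub:braids}

\begin{theorem}
\label{thm:braids}
For each $n \geq 59$, it is undecidable whether a braid normally generates $B_n$.
\end{theorem}

\begin{proof}
Let $S$ be the sphere with $n+1$ marked points obtained by collapsing the boundary of the $n$--marked disc. This gives a homomorphism $B_n \to \Mod(S)$ whose kernel is the centre.

Take $\gamma_1, \ldots, \gamma_{29}$ to bound disjoint twice-marked discs inside the $n$--marked disc, and define $\mu_i$ and $\mu = \mu_1$ as before. Let $Y$ be the component of $S - \mu$ that contains $\alpha = \gamma_1$. It contains at least three of the $n$ points. So there is a curve $\epsilon$ in $Y$ such that the pair of half twists $(\sigma_\alpha, \sigma_\epsilon)$ is conjugate to the pair of standard generators $(\sigma_1, \sigma_2)$. Obtain $\beta$ from $\alpha$ by applying a high power of a pure braid that is pseudo-Anosov on $Y$. Now carry out the framed construction in $B_n$, with $t = \sigma_\alpha$ and $t' = \sigma_\beta$.

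If $w \neq 1$ then, by Theorem~\ref{thm:deep}, the image of $\ncl{f_w}$ in $\Mod(S)$ is free. The image of $B_n$ is not free, so $f_w$ is not a normal generator.

If $w = 1$ then the proofs of Lemma~\ref{lem:split} and Proposition~\ref{prop:yes}, with half twists in place of twists, show that $\sigma_\alpha$ and $\sigma_\epsilon$ commute in $B_n / \ncl{f_w}$. The braid relations then identify all of the standard generators, so this quotient is cyclic. The contributions of the pairs $(R_j, \alpha)$ and $(R_j^{-1}, \beta)$ to the exponent sum of $f_w$ cancel. This leaves the exponent sum of $R_{14}$, which equals that of $v$ and so is one. Hence the quotient is trivial.
\end{proof}

\section{The normal pseudo-Anosov problem}
\label{sec:pA}

The normal closures of Section~\ref{sec:generators} contain the classes $[\rho_i, T_{\delta_i}]$, which are not pseudo-Anosov. To avoid this we replace the commuting twists by commuting periodic classes of coprime orders. In this section $S$ has genus $g$ and no marked points. Fix distinct primes $p_1, \ldots, p_{28} \geq 11$ and let $\nu$ be their product.

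\subsection{A cyclic symmetry}

That cyclic groups act on surfaces of all large genera is classical \cite{Kulkarni}. We need a little more.

\begin{lemma}
\label{lem:symmetry}
If $g$ is sufficiently large then there are a homeomorphism $\theta$ of $S$ of order $\nu$, a pseudo-Anosov homeomorphism commuting with $\theta$, and a subsurface $\Sigma$ of genus three with one boundary component whose $\nu$ translates under $\theta$ are disjoint.
\end{lemma}

\begin{proof}
Consider an orbifold of genus $g_0$ with $k_i$ cone points of order $p_i$. The Riemann--Hurwitz formula for a cover of degree $\nu$ by $S$ reads
\[ g - 1 = \nu (g_0 - 1) + \sum_i k_i \, \frac{\nu}{p_i} \, \frac{p_i - 1}{2}. \]
The coefficient of $k_i$ is a unit modulo $p_i$ and is divisible by each of the other primes. So we can solve this with $2 \leq k_i \leq p_i + 1$, and $g_0 \geq 4$ once $g$ is large.

Define a homomorphism from the orbifold group onto $\ZZ / \nu$ as follows. Send the loops about the cone points of order $p_i$ to elements of order $p_i$ with sum zero. This is possible because $k_i \geq 2$ and $p_i$ is odd. Send one standard generator of the last handle to $1$, and all other handle generators to $0$. The resulting cover is $S$, and we let $\theta$ generate its deck group.

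The first three handles lie in a subsurface that lifts to $\nu$ disjoint copies. Finally, take a pseudo-Anosov homeomorphism of the orbifold. Some power of it preserves the homomorphism, and so lifts to a pseudo-Anosov homeomorphism commuting with $\theta$.
\end{proof}

Let $\Mod(\Sigma)$ be the group of classes that fix $\partial \Sigma$ pointwise. It is perfect \cite[Section~5.1]{FM} and is generated by two elements $x$ and $y$ \cite{Wajnryb}. There is a diagonal homomorphism
\[ \Delta_\Sigma \colon \Mod(\Sigma) \to \Mod(S), \qquad \Delta_\Sigma(z) = \prod_{j \in \ZZ / \nu} \theta^j z \theta^{-j}. \]
The next lemma uses the sparse support trick for wreath products of Neumann and Neumann \cite{NN}.

\begin{lemma}
\label{lem:wreath}
For each $p \in \{p_1, \ldots, p_{28}\}$ there is a $c \in \Mod(S)$ commuting with $\theta^p$ such that $\langle \theta, c \theta c^{-1} \rangle$ contains the image of $\Delta_\Sigma$.
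\end{lemma}

\begin{proof}
For $z \in \Mod(\Sigma)$ and $k \in \ZZ / p$, let $z_k$ be the product of the $\theta^j z \theta^{-j}$ over those $j \in \ZZ / \nu$ with $j \equiv k \pmod p$. Each $z_k$ commutes with $\theta^p$, and $\theta z_k \theta^{-1} = z_{k+1}$. Elements with different subscripts commute.

Let $c = x_0 y_3$. The subgroup $\langle \theta, c \theta c^{-1} \rangle$ contains
\[ \xi = [c, \theta] = x_0 \, x_1^{-1} \, y_3 \, y_4^{-1} \qquad \text{and} \qquad \eta = \theta^4 \xi \theta^{-4} = x_4 \, x_5^{-1} \, y_7 \, y_8^{-1}. \]
As $p \geq 11$, these share only the subscript $4$. So $[\xi, \eta] = [y^{-1}, x]_4$, and conjugating by $\xi$ or $\eta$ acts on this coordinate as conjugation by $y^{-1}$ or $x$. The subgroup therefore contains $z_4$ for every $z$ in the normal closure of $[y^{-1}, x]$ in $\Mod(\Sigma)$. This is the commutator subgroup, and so is all of $\Mod(\Sigma)$. Conjugating by $\theta$ gives every $z_k$, and their product is $\Delta_\Sigma(z)$.
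\end{proof}

\subsection{The reduction}

\begin{theorem}
\label{thm:pA}
If $g$ is sufficiently large then there is an algorithm which takes a word $w$ in the generators of $U$ and returns $f_w \in \Mod(S)$. If $w = 1$ in $U$ then $\ncl{f_w} = \Mod(S)$, and otherwise $\ncl{f_w}$ is free and purely pseudo-Anosov.
\end{theorem}

\begin{proof}
Choose curves $\alpha$, $\epsilon$ and $\epsilon'$ in $\Sigma$ such that $\epsilon$ and $\epsilon'$ are disjoint and each meets $\alpha$ once. Let $A$ and $E$ be the $\theta$--orbits of $\alpha$ and $\epsilon$. Let $\phi$ be a power of the pseudo-Anosov homeomorphism of Lemma~\ref{lem:symmetry}, so high that $A$ and $B = \phi(A)$ fill $S$. The subsurface $\Sigma' = \phi(\Sigma)$ also has disjoint $\theta$--translates. The image of $\Delta_\Sigma$ contains $T_A$ and $T_E$, and that of $\Delta_{\Sigma'}$ contains $T_B$.

Apply Theorem~\ref{thm:deep} with $\mu$ empty and $C = 1$ to obtain $K \leq \Gamma = \langle T_A, T_B \rangle$ and $\ell$. Note that $\Gamma$ commutes with $\theta$. Compute $R_1, \ldots, R_{14} \in K$ from $w$, and list the $28$ pairs $(R_j, \Sigma)$ and $(R_j, \Sigma')$ as $(\rho_i, \Sigma_i)$. Let $c_i$ be given by Lemma~\ref{lem:wreath} for $p_i$ and $\Sigma_i$. Put
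\[ r_i = c_i^{-1} \rho_i c_i \qquad \text{and} \qquad f_w = r_1 \cdots r_{28}. \]

If $w \neq 1$ then $\ncl{f_w}$ lies in the normal closure of $N_w$. This is free and purely pseudo-Anosov by Theorem~\ref{thm:deep}.

Now suppose that $w = 1$, and work in $\Mod(S) / \ncl{f_w}$. Each $r_j$ commutes with $\theta^{p_j}$. Hence $\theta^{\nu / p_i}$ commutes with $r_j$ for every $j \neq i$, and so it also commutes with $r_i$. As $p_i$ and $\nu / p_i$ are coprime, $r_i$ commutes with $\theta$. Thus $\rho_i$ commutes with $c_i \theta c_i^{-1}$ as well as with $\theta$. By Lemma~\ref{lem:wreath}, each $R_j$ commutes with $T_A$, $T_B$ and $T_E$.

The $R_j$ are now central in $\Gamma$ and normally generate $K$, so they generate $K$. Hence $u$ is central in $\Gamma$, and $T_A = v$ commutes with $T_E$. These two multitwists satisfy the braid relation, so $T_A = T_E$. Since $T_{\epsilon'}$ commutes with $T_E$, it commutes with $T_A$. But $\alpha$ is the only component of $A$ that meets $\epsilon'$. So $T_{\epsilon'}$ commutes with $T_\alpha$, and the quotient is trivial by Lemma~\ref{lem:collapse}.
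\end{proof}

\begin{corollary}
\label{cor:pA}
The normal pseudo-Anosov problem is undecidable on every closed, unmarked surface of sufficiently large genus. \qed
\end{corollary}

\section{Small genus}

The bound $29 = 2 \cdot 12 + 5$ comes from Borisov's presentation. A group with $r$ relators and unsolvable word problem would give Corollary~\ref{cor:main} in every genus $g \geq 2r + 5$, by the same proof. The bound implicit in Section~\ref{sec:pA} is far larger, since it exceeds a product of $28$ primes.

When $3 \leq g < 29$ we can take $\mu$ to have $g-1$ components and divide the $29$ pairs into batches of at most $g$. This shows that normal generation by $\lceil 29/g \rceil$ elements is undecidable. We have not settled the case of a single element in these genera.

\end{document}
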